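\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Hardness of Deterministic Sparsification via Short Refutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether sparsification can be derandomized beyond graphs. Given a
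hypergraph on $N$ vertices, or a binary code or subspace of $\ell_1$ of
dimension $N$, the task is to reweight a few edges or coordinates so that
all cuts, weights or norms are preserved within $1\pm\eps$. Sampling gives
near-linear size in polynomial time. We prove that, for every fixed $k$, a
deterministic or Las Vegas polynomial-time algorithm with output size
$s(N)$ yields polynomial-size certificates of strong unsatisfiability for
random $k$-CNF formulas with $n$ variables and
\[
 O\bigl(s(2kn+1)\bigr)
\]
clauses. Thus near-linear size cannot be achieved deterministically, even
for hypergraphs of rank four, unless random 3-CNFs with $n^{1+\gamma}$
clauses have short refutations for every $\gamma>0$. If the known threshold
$n^{k/2}$ is optimal for strong certificates, then the deterministic size
exponent for rank $r$ is exactly $\floor{r/2}$, and no polynomial size is
achievable for codes or for $\ell_1$.
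\end{abstract}

\section{Introduction and results}
\label{sec:intro}

Let $F=f_1+\dots+f_m$ be a sum of nonnegative functions on a common set of
queries. An \emph{$\eps$-sparsifier} of $F$ is a vector $w$ of nonnegative
rational weights with
\begin{equation}
 (1-\eps)F(q)\le\sum_{e=1}^m w_ef_e(q)\le(1+\eps)F(q)
 \qquad\text{for every query }q.                       \label{eq:sparsifier}
\end{equation}
Its \emph{size} is the number of nonzero weights. We consider three kinds
of summands, each with a dimension parameter $N$.\footnote{Summands may
repeat. An algorithm that expects distinct weighted summands can be applied
after merging the copies.}
\begin{itemize}
\item \emph{Cuts of rank $r$.} A summand is a set of at most $r$ out of $N$
vertices. On a query $z\in\{\pm1\}^N$, its value is $0$ if $z$ is constant
on the set and $1$ otherwise.
\item \emph{Binary codes.} A summand is a row $a_e\in\F_2^N$ of a generator
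matrix. On a query $u\in\F_2^N$, its value is
$\ind{\langle a_e,u\rangle\ne0}$.
\item \emph{Subspaces of $\ell_p$.} A summand is a rational row
$a_e\in\R^N$. On a query $u\in\R^N$, its value is $|\langle a_e,u\rangle|^p$.
\end{itemize}
Our bounds also apply to summaries that are not subsets of the input. An
\emph{$\eps$-sketch} is a bit string from which a fixed decoder recovers
every $F(q)$ within a factor $1\pm\eps$. The decoder has unlimited time,
and the size of a sketch is its length.

Call an algorithm \emph{errorless} if it runs in polynomial time and all
its outputs are correct. It may toss coins and give up, provided that on
each input at least one run produces an output. This covers deterministic
algorithms and, after truncation, Las Vegas algorithms with polynomial
expected time.

For cuts, codes and $\ell_1$, random sampling finds sparsifiers of size
$N\operatorname{polylog}(N)/\eps^2$, with a small probability of error.
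For graphs, linear size is achievable deterministically~\cite{BSS12}. To
our knowledge it has remained open whether the other three constructions
can be derandomized. We give a negative answer, conditional on the hardness
of certifying that random formulas are unsatisfiable.

Some assumption is needed. For cuts and codes, \eqref{eq:sparsifier} is a
$\mathsf{coNP}$ condition, so $\mathsf P=\NP$ would give a deterministic
algorithm. The answer does not conflict with $\mathsf P=\mathsf{BPP}$,
since no efficient test of \eqref{eq:sparsifier} is available.

\subsection{Main result}

A $k$-CNF formula with $n$ variables and $m$ clauses is a pair
$\Phi=(H,y)$. The \emph{scopes} $H$ are a list of $m$ ordered $k$-tuples of
distinct variables, and the \emph{signs} are $y\in(\{0,1\}^k)^m$. If
variable $i$ occupies position $j$ of clause $e$, that literal is true
under an assignment $x$ when $x_i\ne y_{e,j}$. We write $n$ in unary. In a
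random formula, all scopes and signs are independent and uniform.

Let $v_\Phi(x)$ be the number of clauses violated by $x$. Its average over
$x$ is $2^{-k}m$. For $0<\kappa<2^{-k}$, a \emph{$\kappa$-refutation
system} is a language in $\NP$ whose members are $k$-CNFs with
\begin{equation}
 v_\Phi(x)\ge(2^{-k}-\kappa)m\qquad\text{for every }x.  \label{eq:strong}
\end{equation}
In particular, every member has a polynomial-size proof of
unsatisfiability. The following implication is unconditional.

\begin{theorem}
\label{thm:main}
Fix $k\ge3$ and $0<\kappa<2^{-k}$. Consider cuts of rank $2\ceil{k/2}$,
binary codes, or subspaces of $\ell_p$ for a fixed $p>0$ that is not an
even integer. There are constants $\eps,\delta>0$ such that every errorless
algorithm for $\eps$-sparsifiers or $\eps$-sketches yields a
$\kappa$-refutation system $L$ with the following property.

Suppose that, on instances with $m$ summands and $N=2kn+1$, all outputs of
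the algorithm have size at most $\delta m$. Then, for every list $H$ of $m$
scopes on $n$ variables,
\begin{equation}
 \Pr_y\bigl[(H,y)\in L\bigr]\ge1-2^{-\kappa^2m/16}.     \label{eq:main}
\end{equation}
One may take $\eps=\kappa/8$ for codes and $\eps=\kappa/56$ for cuts of
rank four.
\end{theorem}

We encode a formula so that its sparsifier approximates $v_\Phi$ at all
assignments. The output is much shorter than the sign vector, so a typical
formula shares its output with many others. Among them we find a constant
number whose signs are almost evenly spread at most clause positions. Every
assignment violates about $2^{-k}m$ clauses on average over this list. The
list is the certificate, and the verifier reruns the algorithm to check
that the outputs coincide. The prover may choose very atypical inputs,
which is why the argument does not apply to sampling algorithms.

\subsection{Size exponents}

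Let $\rho(k)$ be the infimum of the $c>1$ such that, for every $\kappa$,
some $\kappa$-refutation system contains a random $k$-CNF with $\ceil{n^c}$
clauses with probability $1-o(1)$. Spectral algorithms give
$\rho(k)\le k/2$~\cite{AOW15}, and we know of no better bound. For a
sparsification problem, its \emph{errorless exponent} is the infimum of the
$c\ge1$ such that, for every fixed $\eps>0$, an errorless algorithm finds
$\eps$-sparsifiers of size $O(N^c)$. Write $d(r)$ for this exponent for
cuts of rank $r$.

For the upper bound we use a theorem of de Carli Silva, Harvey, and
Sato~\cite{dCSHS16}. Given positive semidefinite $D\times D$ matrices $B_e$
with sum $B$, and $0<\eps<1$, a deterministic polynomial-time algorithm
finds $w\ge0$ with $O(D/\eps^2)$ nonzero entries and
\begin{equation}
 B\preceq\sum_ew_eB_e\preceq(1+\eps)B.                  \label{eq:psd}
\end{equation}

\begin{corollary}
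\label{cor:exponents}
For $r\ge4$ and $3\le k\le2\floor{r/2}$,
\[
 \rho(k)\le d(r)\le\floor{r/2}.
\]
The errorless exponent is at least $\sup_k\rho(k)$ for cuts of unrestricted
rank, for binary codes, and for subspaces of $\ell_p$ when $p$ is not an
even integer.
\end{corollary}
\begin{proof}
If size $O(N^c)$ is achievable, Theorem~\ref{thm:main} applies with
$m=\ceil{n^{c'}}$ for every $c'>c$ and all large $n$. This gives the lower
bounds.

For the upper bound, put $z^I=\prod_{i\in I}z_i$. Split each vertex set $I$
of even size into equal halves $I',I''$. The indicator that $z$ is constant
on a nonempty edge $E$ is $2^{1-|E|}\sum_Iz^I$, summed over the $2^{|E|-1}$
even subsets of $E$. Since $(z^{I'}-z^{I''})^2=2(1-z^I)$, the cut function
of $E$ equals
\[
 2^{-|E|}\sum_I\bigl(z^{I'}-z^{I''}\bigr)^2.
\]
This is a positive semidefinite quadratic form in the $O(N^{\floor{r/2}})$
monomials of degree at most $r/2$. Apply \eqref{eq:psd}.
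\end{proof}

We obtain three conclusions from three assumptions.
\begin{enumerate}
\item Assume that, for every constant $\Delta$, no $\NP$ set of
unsatisfiable formulas contains most 3-CNFs with $\Delta n$ clauses. This
is the nondeterministic form of Feige's hypothesis~\cite{Fei02,HS17}. Then
no errorless algorithm achieves size $O(N)$ for rank-four cuts, codes or
$\ell_1$, for a sufficiently small constant $\eps$.
\item Assume the same for $n^{1+\gamma}$ clauses, for some $\gamma>0$. Then
$\rho(3)>1$, and size $N^{1+o(1)}$ is impossible as well. Rank four is the
exact boundary, because the construction above has linear size for ranks
two and three.
\item Assume that $\rho(k)$ is unbounded. Then no polynomial in $N$ bounds
the errorless size for codes, for $\ell_1$, or for cuts of unrestricted
rank. If $\rho(k)=k/2$ for all even $k$, then also $d(r)=\floor{r/2}$ for
every $r\ge2$.
\end{enumerate}
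The lower bounds pass to spectral hypergraph sparsifiers and to sums of
submodular functions, which include cuts as a special case. They also pass
to spectral sparsification of Cayley graphs on $\F_2^N$ by reweighting a
given list of generators, since the Laplacian eigenvalues are twice the
codeword weights. Section~\ref{sec:extensions} treats polynomial distortion
and clustering coresets.

\subsection{Previous work and the scope of the result}

Bencz\'ur and Karger sparsified graph cuts to $O(N\log N/\eps^2)$ edges by
sampling~\cite{BK96}. Batson, Spielman, and Srivastava obtained
$O(N/\eps^2)$ edges deterministically~\cite{BSS12}, and \cite{dCSHS16}
extended this to rank three. For hypergraphs, Kogan and Krauthgamer
obtained $O(N(r+\log N)/\eps^2)$ edges~\cite{KK15}, and Chen, Khanna, and
Nagda removed the dependence on $r$~\cite{CKN20}. Both algorithms are
randomized. The use of hypergraph cuts to sketch the values of a CNF
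formula already appears in~\cite{KK15}.

Khanna, Putterman, and Sudan proved that codes have near-linear
sparsifiers~\cite{KPS24} and later found them in randomized polynomial
time~\cite{KPS25}. For $\ell_1$, the bound $O(N\log N/\eps^2)$ is due to
Talagrand~\cite{Tal90}, with a sampling algorithm by Cohen and
Peng~\cite{CP15}. For even $p$, Schechtman applied~\cite{BSS12} to
monomials of degree $p/2$~\cite{Sch11}. This gives polynomial size
deterministically and explains the exception in Theorem~\ref{thm:main}.
The upper bound in Corollary~\ref{cor:exponents} uses the same device.

Below $n^{k/2-\gamma}$ clauses, sum-of-squares refutations of random
formulas need polynomially large degree~\cite{KMOW17}. Feige, Kim, and Ofek
showed that short proofs of plain unsatisfiability nevertheless exist for
3-CNFs with $O(n^{7/5})$ clauses~\cite{FKO06}. Guruswami, Kothari, and
Manohar extended such proofs to larger $k$ and arbitrary
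scopes~\cite{GKM22}. These proofs do not establish \eqref{eq:strong}. An
errorless exponent below $7/5$ for rank-four cuts would improve
on~\cite{FKO06}. The equality $\rho(k)=k/2$ is a stronger assumption, which
we use only for the exact value of $d(r)$.

The closest earlier results concern range avoidance, the task of finding a
string outside the image of a stretching circuit. Ilango, Li, and Williams
ruled out deterministic algorithms for it, assuming subexponentially secure
obfuscation and $\NP\ne\mathsf{coNP}$~\cite{ILW23}. Chen and Li treated
restricted circuits and the remote point problem under assumptions against
nondeterministic adversaries~\cite{CL24}. Ilango~\cite{Ila25} and Ren,
Wang, and Zhong~\cite{RWZ26} derived hardness from demi-bits. We take from
this line of work the idea that a run of an always-correct algorithm can
serve as a proof.

Certificates built from popular outputs of a compression map go back to
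Fortnow and Santhanam~\cite{FS11}. Dell and van Melkebeek used them to
limit sparsification that preserves satisfiability exactly~\cite{DvM14}.
Here the guarantee is approximate, and randomized compression is possible.
Our contribution is a certificate that separates errorless algorithms from
sampling for these problems.

\section{Clauses as summands}
\label{sec:encoding}

We want to read off the violation of a clause from a few queries to one
summand. An \emph{encoding of cost $\Lambda$} assigns a summand $f_C$,
computable in polynomial time, to each clause $C$ on $n$ variables. For
each assignment $x$, there must be finitely many queries $q_i$ and real
coefficients $\lambda_i$ such that, for every $C$,
\begin{equation}
 \sum_i\lambda_if_C(q_i)=\ind{x\text{ violates }C},
 \qquad
 \sum_i|\lambda_i|f_C(q_i)\le\Lambda.                   \label{eq:encoding}
\end{equation}
The queries and coefficients occur only in the analysis, so they need not
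be computable.

Encode a formula $\Phi$ with clauses $C_1,\dots,C_m$ as
$F_\Phi=\sum_ef_{C_e}$. If a function $\widetilde F$ is within a factor
$1\pm\eps$ of $F_\Phi$ at every query, then
\begin{equation}
 \Bigl|\sum_i\lambda_i\widetilde F(q_i)-v_\Phi(x)\Bigr|
 \le\eps\sum_i|\lambda_i|F_\Phi(q_i)\le\eps\Lambda m.   \label{eq:additive}
\end{equation}

\begin{lemma}[Encodings]
\label{lem:encoding}
Put $N=2kn+1$ and $r=2\ceil{k/2}$. There are encodings of cost $2^{r-1}-1$
by cuts of rank $r$, of cost $1$ by binary codes, and of cost $O_{k,p}(1)$
by subspaces of $\ell_p$, for every $p>0$ that is not an even integer.
\end{lemma}
\begin{proof}
Use one coordinate $(j,\ell)$ for each position $j\in[k]=\{1,\dots,k\}$ and
each literal $\ell$, and one extra coordinate $*$. For
$C=(\ell_1,\dots,\ell_k)$, put $E_C=\{(j,\ell_j):j\in[k]\}$. Let $a_C$ be
the indicator vector of $E_C\cup\{*\}$.

Fix $x$. For $J\subseteq[k]$, let $z_J\in\{\pm1\}^N$ equal $-1$ exactly at
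those $(j,\ell)$ with $j\in J$ and $\ell$ true under $x$. Let $\chi_J(C)$
be the product of $z_J$ over $E_C$. Then
\[
 \ind{x\text{ violates }C}
 =\prod_{j=1}^k\frac{1+\chi_{\{j\}}(C)}2
 =2^{-k}\sum_{J\subseteq[k]}\chi_J(C).
\]
For cuts and codes it therefore suffices to represent each $\chi_J$ at the
stated cost.

For cuts, take the edge $E_C$ when $k$ is even and $E_C\cup\{*\}$ when $k$
is odd. It has one vertex in each of $r$ layers, where a layer is a clause
position or the vertex $*$. For $\sigma\in\{\pm1\}^r$, obtain $\sigma z_J$
by multiplying layer $j$ by $\sigma_j$. Exactly two opposite vectors
$\sigma$ leave the edge uncut. Since $r$ is even, both have
$\sigma_1\cdots\sigma_r=\chi_J(C)$. These products sum to zero over all
$\sigma$, so
\[
 \chi_J(C)=-\frac12\sum_\sigma\sigma_1\cdots\sigma_r\,f_C(\sigma z_J).
\]
The cost is $(2^r-2)/2$.

For codes, take the row $a_C$ over $\F_2$ and write $z_J=(-1)^{u_J}$. Let
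$u_J'$ be $u_J$ with coordinate $*$ flipped. Then
$\chi_J(C)=f_C(u_J')-f_C(u_J)$, and these two values sum to one.

For $\ell_p$, take the row $a_C$ over $\R$. Let $u_\alpha$ equal $\alpha$
at $*$, one at the true literals, and zero at the false ones. Then
$f_C(u_\alpha)=|t+\alpha|^p$, where $t\in\{0,\dots,k\}$ counts the true
literals of $C$. We claim that the vectors $(|t+\alpha|^p)_{t=0}^k$, for
$\alpha\in\R$, span $\R^{k+1}$. Indeed, suppose that
$\sum_t\mu_t|t+\alpha|^p=0$ for all $\alpha$. The function $|t+\alpha|^p$
is not infinitely differentiable at $\alpha=-t$, whereas the other $k$
functions are. Hence each $\mu_t$ vanishes. So $\ind{t=0}$ is a finite
combination of these vectors, with coefficients and values of $\alpha$
depending only on $k$ and $p$.
\end{proof}

\section{Balancing a large set of signs}
\label{sec:balance}

Put $\Sigma=\{0,1\}^k$, let $U$ be the uniform distribution on $\Sigma$,
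and write $\TV$ for total variation distance. For a list
$y^1,\dots,y^T\in\Sigma^m$, let $\nu_e$ be the empirical distribution of
$y^1_e,\dots,y^T_e$. The \emph{imbalance} of the list is
$\frac1m\sum_e\TV(\nu_e,U)$. It can be computed exactly in polynomial time.

Fix scopes $H$ and an assignment $x$. At position $e$, exactly one sign
pattern makes the clause false under $x$. This pattern has frequency at
least $2^{-k}-\TV(\nu_e,U)$ in the list. Consequently, a list of imbalance
at most $\eta$ satisfies
\begin{equation}
 \frac1T\sum_{i=1}^Tv_{(H,y^i)}(x)\ge(2^{-k}-\eta)m
 \qquad\text{for every }x.                              \label{eq:average}
\end{equation}

\begin{lemma}[Balanced lists]
\label{lem:balance}
Let $\mathcal C\subseteq\Sigma^m$ have density at least $2^{-\kappa^2m/8}$,
and put $T=\ceil{2^{k+2}/\kappa^2}$. Some list of $T$ elements of
$\mathcal C$, with repetitions allowed, has imbalance at most $\kappa/2$.
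\end{lemma}
\begin{proof}
Let $Y$ be uniform on $\mathcal C$, and let $\mu_e$ be the law of $Y_e$.
Writing $\mathrm h$ for entropy in bits, subadditivity gives
\[
 \sum_e\bigl(k-\mathrm h(Y_e)\bigr)\le km-\mathrm h(Y)\le\kappa^2m/8.
\]
By Pinsker's inequality, $\TV(\mu_e,U)^2\le(k-\mathrm h(Y_e))/2$. The
average of $\TV(\mu_e,U)$ over $e$ is therefore at most $\kappa/4$, by
Cauchy--Schwarz.

Draw the list as $T$ independent copies of $Y$. For $a\in\Sigma$, the
frequency $\nu_e(a)$ has mean $\mu_e(a)$ and variance at most $\mu_e(a)/T$.
Thus
\[
 \E\,\TV(\nu_e,\mu_e)\le\frac12\sum_{a\in\Sigma}\sqrt{\mu_e(a)/T}
 \le\frac12\sqrt{2^k/T}\le\frac\kappa4.
\]
The expected imbalance is at most $\kappa/2$, so some list meets this
bound.
\end{proof}

\section{Refuting by collisions}
\label{sec:collisions}

\paragraph{Labels for the outputs.}
Fix an encoding of cost $\Lambda$, scopes $H$, and
$\eps\le\kappa/(8\Lambda)$. Choose a rational $0<\delta\le\kappa/8$,
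depending only on $k$ and $\kappa$, so small that
\begin{equation}
 \bigl(3\mathrm e^2\,2^k/\delta^2\bigr)^\delta\le2^{\kappa^2/16}.
                                                        \label{eq:delta}
\end{equation}
Consider a correct output of size at most $\delta m$ for the formula
$\Phi=(H,y)$. If it is a sketch, its \emph{label} is the sketch itself. If
it is a sparsifier $w$, its label is the set of triples
$(e,y_e,\floor{w_e})$ with $w_e\ne0$.

A label, together with $H$, determines each $v_\Phi(x)$ to within
$\kappa m/4$. For a sketch, apply \eqref{eq:additive} to the decoded
function. For a sparsifier, \eqref{eq:encoding} and \eqref{eq:additive}
give
\begin{equation}
 \Bigl|\sum_ew_e\ind{x\text{ violates }C_e}-v_\Phi(x)\Bigr|\le\kappa m/8,
                                                        \label{eq:weighted}
\end{equation}
and rounding the weights changes the sum by at most
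$\delta m\le\kappa m/8$. Hence two formulas $\Phi,\Phi'$ with the same
scopes and a common label satisfy
\begin{equation}
 |v_\Phi(x)-v_{\Phi'}(x)|\le\kappa m/2
 \qquad\text{for every }x.                              \label{eq:collision}
\end{equation}

There are few labels. Averaging \eqref{eq:weighted} over $x$ shows that
$\sum_ew_e\le m+2^k\kappa m/8\le2m$. The support has at most
$\sum_{i\le\delta m}\binom mi\le(\mathrm e/\delta)^{\delta m}$ choices, and
its signs have at most $2^{k\delta m}$. On a support of size
$i\le\delta m$, the rounded weights have at most
$\binom{2m+i}{i}\le\binom{3m}{i}\le(3\mathrm e/\delta)^{\delta m}$ choices.
By \eqref{eq:delta}, there are at most $2^{\kappa^2m/16}$ labels for the
given $H$. The same bound covers sketches, since at most $4^{\delta m}$
strings have length at most $\delta m$.

\begin{proposition}
\label{prop:collision}
Fix an encoding of cost $\Lambda=\Lambda(n)$. Let $A$ be an errorless
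algorithm that computes an $\eps$-sparsifier or $\eps$-sketch of $F_\Phi$,
for $\eps\le\kappa/(8\Lambda)$, in time polynomial in $n+m$. There is a
$\kappa$-refutation system $L$ that satisfies \eqref{eq:main} for all
scopes $H$ on which every output of $A$ has size at most $\delta m$.
\end{proposition}
\begin{proof}
Take $T$ as in Lemma~\ref{lem:balance}. A witness for $\Phi=(H,y)$ consists
of sign vectors $y^1,\dots,y^T$ and the coins for $T+1$ runs of $A$. The
verifier performs these runs on the encodings of
$(H,y),(H,y^1),\dots,(H,y^T)$. It accepts if all runs produce outputs of
size at most $\delta m$, all the labels agree, and the list
$y^1,\dots,y^T$ has imbalance at most $\kappa/2$.\footnote{For irrational
$\kappa$, use a rational threshold slightly below $\kappa/2$. The proof of
Lemma~\ref{lem:balance} leaves room for this, because it drops a factor
$\ln2$ in Pinsker's inequality.} This takes polynomial time, so the
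accepted formulas form a language $L\in\NP$.

If the verifier accepts, all these outputs are correct, since $A$ is
errorless. By \eqref{eq:collision} and \eqref{eq:average}, every $x$
satisfies
\[
 v_\Phi(x)\ge\frac1T\sum_{i=1}^Tv_{(H,y^i)}(x)-\frac{\kappa m}2
 \ge(2^{-k}-\kappa)m.
\]
Thus $L$ is a $\kappa$-refutation system.

Now fix $H$ as in the statement. For each $y\in\Sigma^m$, select one run
that produces an output, and partition $\Sigma^m$ by the resulting labels.
There are at most $2^{\kappa^2m/16}$ classes. Those of density less than
$2^{-\kappa^2m/8}$ therefore have total density at most
$2^{-\kappa^2m/16}$. If $y$ lies in any other class,
Lemma~\ref{lem:balance} supplies a list in that class. This list and the
selected runs form an accepted witness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the encoding from Lemma~\ref{lem:encoding}. It turns a formula into an
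instance with $m$ summands and $N=2kn+1$, and its cost $\Lambda$ is a
constant. Put $\eps=\kappa/(8\Lambda)$ and apply
Proposition~\ref{prop:collision}. The stated values of $\eps$ come from
$\Lambda=1$ for codes and $\Lambda=7$ for rank four.
\end{proof}

The verifier calls the algorithm only a constant number of times. Hence a
quasipolynomial-time or subexponential-time algorithm gives nondeterministic
refutation within the same kind of time bound.

\section{Coarser sparsifiers and coresets}
\label{sec:extensions}

For codes, the obstacle persists at polynomial distortion. By the next
proposition, size $O(N^c)$ with distortion $N^\theta$, for any $c<7/5$ and
$\theta<1/5$, would already improve on~\cite{FKO06}. Its first step is
Feige's reduction from 3-CNFs to parity constraints~\cite{Fei02}.

\begin{proposition}
Fix $c\ge1$ and a rational $\theta>0$. Suppose that an errorless algorithm
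finds, for every binary code, weights $w\ge0$ with $O(N^c)$ nonzero entries
and
\[
 F\le\sum_ew_ef_e\le N^\theta F.
\]
Then, for every $c'>\max\{c,1+2\theta\}$, some $\NP$ set of unsatisfiable
formulas contains a random 3-CNF with $m=\ceil{n^{c'}}$ clauses with
probability $1-o(1)$.
\end{proposition}
\begin{proof}
Put $\xi_i=(-1)^{x_i}$. If position $j$ of clause $e$ holds variable $i$,
let $t_{e,j}=(-1)^{y_{e,j}}\xi_i$. This equals $1$ exactly when the literal
is false. A satisfying assignment has $\prod_j(1+t_{e,j})=0$ for all $e$.
Expanding and summing gives
\[
 \sum_e(1+t_{e,1}t_{e,2}t_{e,3})=-\langle g,\xi\rangle-\xi^{\mathsf T}M\xi,
\]
where $g$ collects the linear terms and the symmetric matrix $M$ collects
the quadratic terms.

For a random formula, $\E\|g\|_1\le\sqrt{3mn}$. The matrix $M$ is a sum of
$m$ independent mean-zero matrices $M_e$ with $\|M_e\|\le1$ and
$\E M_e^2=\frac3{2n}I$. The matrix Bernstein inequality~\cite{Tro12} gives
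\[
 \Pr[\|M\|\ge t]\le2n\exp\Bigl(-\frac{t^2}{3m/n+2t/3}\Bigr).
\]
Put $R=\ceil{\sqrt{mn}}\ceil{\log_2n}$. With probability $1-o(1)$, both
$\|g\|_1\le R$ and $n\|M\|\le R$. The verifier checks these bounds. They
imply that a satisfying assignment makes an even number of literals true in
at most $R$ clauses.

Let $h_e\in\F_2^n$ be the indicator of scope $e$, and put
$b_e=1+\sum_jy_{e,j}\in\F_2$. Given the scopes, $b$ is uniform. Let $F_b$
be the code instance with rows $(h_e,b_e)$ and $N=n+1$. A satisfying
assignment has $F_b(x,1)\le R$.

Label an output $w$ by the triples $(e,b_e,\floor{mw_e})$ on its support.
Each row is nonzero, so $w_e\le N^\theta m$. There are thus
$2^{O(n^c\log n)}=2^{o(m)}$ labels. Select one output for each $b$. With
probability $1-o(1)$, the class of $b$ has density at least $2^{-m/10}$. A
Hamming ball of radius $m/4$ has density at most
$\mathrm e^{-m/8}<2^{-m/10}$, so this class contains some $b'$ at distance
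greater than $m/4$ from $b$.

The witness is $b'$ together with the two runs. The verifier checks the
distance, the equality of labels, and the inequality
$(N^\theta+1)R+1\le m/4$, which holds for large $n$. Equal labels imply
$F_{b'}\le N^\theta F_b+1$. A satisfying assignment would therefore give
\[
 m/4<F_b(x,1)+F_{b'}(x,1)\le(N^\theta+1)R+1,
\]
a contradiction.
\end{proof}

A \emph{2-means coreset} of points $a_e\in\R^N$ is a sparsifier for the
summands $f_e(q,q')=\min\{\|a_e-q\|^2,\|a_e-q'\|^2\}$. Cohen-Addad,
Saulpic, and Schwiegelshohn construct small clustering coresets
deterministically, in time exponential in a power of
$1/\eps$~\cite{CSS23}. If $\rho(k)$ is unbounded, time and size cannot both
be polynomial.

\begin{proposition}
Fix $c\ge1$. Suppose that an errorless algorithm finds 2-means coresets or
sketches of size $O((N/\eps)^c)$, in time polynomial in the input length
and $1/\eps$. Then $\rho(k)\le2c$ for every $k\ge3$.
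\end{proposition}
\begin{proof}
Use the points $a_C$ from Lemma~\ref{lem:encoding}. We have
$f_C(0,0)=k+1$ and $f_C(u,-u)=k+1+\|u\|^2-2|\langle a_C,u\rangle|$. Hence
\[
 |\langle a_C,u\rangle|
 =\frac{k+1+\|u\|^2}{2(k+1)}\,f_C(0,0)-\frac12f_C(u,-u).
\]
The queries of the $\ell_1$ encoding have $\|u\|^2=O_k(n)$. Substituting
this identity into that encoding gives an encoding by 2-means of cost
$O_k(n)$. Proposition~\ref{prop:collision} applies with
$\eps=\Theta_{k,\kappa}(1/n)$ and outputs of size $O(n^{2c})$. This is at
most $\delta m$ for $m=\ceil{n^{c'}}$, any $c'>2c$, and all large $n$.
\end{proof}

\section*{AI disclosure}

This paper, including its proofs, was produced by Claude, an AI system.

\end{document}
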